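# Almost sure global well-posedness of the periodic cubic NLS below white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Wick ordered cubic nonlinear Schrödinger equation on the circle, focusing or defocusing, with Gaussian initial data $\sum g_n\langle n\rangle^{-\alpha}e^{inx}$. White noise, $\alpha=0$, is critical for the probabilistic scaling. For every $-\frac16<\alpha\le0$ we construct global solutions as limits in probability of $L^2$ solutions with regularized data. The threshold is sharp: for $-\frac14<\alpha\le-\frac16$ a second divergent phase appears and convergence fails. Modulo a spatially constant phase, convergence holds for all $-\frac14<\alpha\le0$.

## 1. Introduction

We study the Wick ordered cubic nonlinear Schrödinger equation (NLS) on $\mathbb T=\mathbb R/2\pi\mathbb Z$,
$$iu_t-u_{xx}\pm\Big(|u|^2-2\int_{\mathbb T}|u|^2\Big)u=0,\tag{1.1}$$
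where $\int_{\mathbb T}$ always refers to the measure $dx/2\pi$. The initial data are
$$u_0=\sum_{n\in\mathbb Z}\frac{g_n}{\langle n\rangle^{\alpha}}e^{inx},\qquad\langle n\rangle=(1+n^2)^{1/2},\tag{1.2}$$
with independent complex Gaussians $g_n$, $\mathbb E|g_n|^2=1$. Almost surely, $u_0\in H^s$ exactly when $s<\alpha-\frac12$.

### 1.1. Low regularity well-posedness theory

The following results cover $\alpha>0$.

- Bourgain [2] proved global well-posedness in $L^2$. Below $L^2$ the Wick ordering cannot be omitted [13].
- Colliander and Oh [6] proved almost sure local well-posedness for $\alpha>\frac16$ and global well-posedness for $\alpha>\frac5{12}$, using nonlinear smoothing.
- Oh and Wang [23] proved global well-posedness in $\mathcal FL^p$ for all $p<\infty$. This includes (1.2) for every $\alpha>0$.

### 1.2. White noise

The value $\alpha=0$ gives white noise. It is formally invariant [20], and it is critical for the probabilistic scaling of Deng, Nahmod and Yue [9]. White noise dynamics were constructed for the fourth order NLS in [22].

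For (1.1), the closest work is the recent preprint of Deya [10]. It proves that in the defocusing case the Galerkin approximations started from white noise converge to a flow that preserves white noise. The proof builds Birkhoff coordinates on white noise. To our knowledge the focusing case (see [1]) and all values $\alpha<0$ were open. Local solutions beyond the probabilistic scaling were obtained in [4] for a different problem, the radial NLS on a ball.

### 1.3. Almost sure global well-posedness

Let $-\frac14<\alpha\le0$ and fix $p\in(\frac23-\alpha,1-\alpha)$. For example, $p=\frac{19}{20}$ is always allowed. Let $u_N$ be the global $L^2$ solution of (1.1) with data
$$u_N(0)=(1-N^{-2}\partial_x^2)^{-p/2}u_0.\tag{1.3}$$
Spaces $C(\mathbb R;X)$ carry the topology of locally uniform convergence.

**Theorem 1.** *Take either sign in (1.1), and let $s<\alpha-\frac12$.*

*(i) If $-\frac16<\alpha\le0$, then $u_N$ converges in probability in $C(\mathbb R;H^s(\mathbb T))$ to a limit $u$ independent of $p$. For each $t$, the law of $u(t)$ is absolutely continuous with respect to that of $u_0$. If $\alpha=0$, then $u(t)$ is a white noise for each $t$.*

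*(ii) If $-\frac14<\alpha\le-\frac16$, then no subsequence of $u_N$ converges in probability in $C([-t_*,t_*];H^s(\mathbb T))$, for any $t_*>0$.*

Thus, for almost every $u_0$, part (i) gives a global solution which is a measurable function of $u_0$. It solves (1.1) in the sense that the nonlinear terms of $u_N$ converge as distributions. In terms of regularity, the threshold is $H^{-2/3}$.

### 1.4. A second renormalization

The failure in (ii) is caused by a phase. Put $V_n=\langle n\rangle^{-2\alpha}\langle n/N\rangle^{-2p}$ and
$$C_N=2\sum_{n\ne0}\sum_{l\ne n}\frac{V_n^2V_l}{n^2(n-l)^2}.\tag{1.4}$$
This converges if $\alpha>-\frac16$. It has size $\log N$ if $\alpha=-\frac16$, and size $N^{-6\alpha-1}$ if $\alpha<-\frac16$. Let $H^s/U(1)$ be the quotient with distance $\inf_{\phi\in\mathbb R}\|u-e^{i\phi}\tilde u\|_{H^s}$.

**Theorem 2.** *Take either sign in (1.1), and let $s<\alpha-\frac12$.*

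*(i) For every $-\frac14<\alpha\le0$, $u_N$ converges in probability in $C(\mathbb R;H^s/U(1))$.*

*(ii) If $-\frac5{28}<\alpha\le0$, then $e^{\pm iC_Nt}u_N$ converges in probability in $C(\mathbb R;H^s)$, with the sign of (1.1). In particular, for $-\frac5{28}<\alpha\le-\frac16$, $u_N$ tends to zero in probability as a space-time distribution.*

We describe the scheme of the proof. We write the NLS flow as a regularized flow $H_{\kappa_0}$ composed with the commuting dyadic differences $H_{2\kappa}-H_\kappa$, $\kappa\ge\kappa_0$. The first factor is globally Lipschitz in a suitable metric.

Each dyadic factor almost preserves the Gaussian measure. The reason is that the quadratic form of the measure differs from a conserved quantity by terms whose fluctuation at scale $\kappa$ is about $\kappa^{-2\alpha-1/2}$. On typical data, each dyadic factor also acts almost as multiplication by a constant phase. An induction over scales proves these two facts together and gives Theorem 2(i). We then compute the total phase from the Lax pair. Its divergent part consists of the Wick term and $C_N$.

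Several tools come from earlier work. The method of commuting flows is due to Killip and Vişan [16] and was used with white noise in [15]. The flows $H_\kappa$ and the Green's function identities for NLS come from [14], and the conservation laws from [17]. Measures built by averaging such conservation laws appear in [5]. The change of variables follows [8, 24], and the union bound over times follows [3]. We control the Lax operator as a rough path [7, 19], as is also done in [10], and estimate iterated integrals by the Poincaré inequality, in the spirit of [18]. The matrix $S$ in Subsection 4.2 is the spin field of [25].

### 1.5. Remarks

**Remark 1.1.** The theorems concern the regularizations (1.3). We do not treat sharp frequency cutoffs, and we do not prove uniqueness in a class of rough solutions. The Galerkin scheme of [10] produces an additional constant frequency shift, and we do not compare the two limits.

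**Remark 1.2.** We prove nothing for $\alpha\le-\frac14$. There, the terms $g_{n+1}\overline{g_{k+1}}g_k$ contribute a variance comparable to $\sum_k\langle k\rangle^{-4\alpha-2}=\infty$ to the $n$th mode of the second Picard iterate. This is variance blowup in the sense of [21], and it suggests that Theorem 2(i) is optimal. We also expect Theorem 2(ii) to hold for all $\alpha>-\frac14$, but we have not proved this.

Section 2 fixes notation and Section 3 collects the lemmata. Section 4 proves convergence modulo phase. Section 5 computes the phase and completes both theorems.

## 2. Notation

Put $\beta=-\alpha$, let $\nu=\pm1$ be the sign in (1.1), and set $q=\bar u/\sqrt2$, $r=\nu\bar q$, $\mathcal M=\int_{\mathbb T}|q|^2$. Let $\Phi_t$ be the $L^2$ flow of
$$iq_t+q_{xx}=2\nu|q|^2q.\tag{2.1}$$
Then $u_N(t)$ corresponds to $e^{4i\nu\mathcal Mt}\Phi_tq^N$, where $q^N$ has independent Gaussian Fourier coefficients of variance $\rho_k=V_k/2$. Let $\mu$ be the law of $q^N$, and put $f_k=1/\rho_k$. A *rotation* is multiplication by a constant of modulus one.

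Let $s_0=p-\beta-\frac12\in(\frac16,\frac12)$. Fix $s_*$ with $\max(\frac16,2s_0-\frac12)<s_*<s_0$, so that $q^N\in H^{s_*}$ almost surely. We may assume $-1<s<s_1<-\beta-\frac12$. With $\eta>0$ sufficiently small in terms of $\alpha$ and $p$, put
$$\delta_0=\tfrac12\min(\tfrac14-\beta,\,1+\beta-p),\quad\gamma=\tfrac12-\beta-\eta>\tfrac14,\quad z_N=\min(z,N),\quad e_z=z_N^{1/2+\beta}/z.$$
The letter $\kappa$ denotes a dyadic number. Constants are independent of $N$, except in the proof of Lemma 3.6.

Let $\sigma=\operatorname{diag}(1,-1)$ and $U=U(q)=\begin{pmatrix}0&q\\ r&0\end{pmatrix}$. Let $T^z(x,y)$ be the transfer matrix of
$$\partial_x\psi=(z\sigma+U)\psi,\tag{2.2}$$
and put $T=T^0$. For a function $F$ of $U$, we write $F_j$ for its homogeneous part of degree $j$, and $\partial_vF$ for its derivative in the direction $U(v)$. Two-digit subscripts denote matrix entries, a prime denotes $\partial_z$, and $D=-i\partial_x$. Define
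$$\|q\|_z=\max_{1\le j\le3}\ \sup_{0<x-y\le1/z}\frac{|T_j(x,y)|^{1/j}}{(z(x-y))^\gamma},\qquad d(q,\tilde q)=\|q-\tilde q\|_{H^s}+\sup_{0\le x\le2\pi}|T(x,0)-\tilde T(x,0)|.$$

Let $\mathcal D(z)=\operatorname{tr}T^z(2\pi,0)$. Suppose that $\operatorname{Re}z>0$ and that the Floquet multipliers $\Lambda^{\pm1}$ satisfy $|\Lambda|>1$. Let $\psi^\pm$ be the corresponding solutions of (2.2). Let $G(x;z)$ be the matrix with $G\psi^\pm=\pm\psi^\pm$, so that
$$G=\frac{2T^z(x+2\pi,x)-\mathcal D}{\Lambda-\Lambda^{-1}}.$$
The ratios $m=\psi_2^+/\psi_1^+$ and $n=\psi_1^-/\psi_2^-$ satisfy
$$\partial_xm=r-2zm-qm^2,\quad\partial_xn=q+2zn-rn^2,\quad G=\frac1{1-mn}\begin{pmatrix}1+mn&-2n\\2m&-1-mn\end{pmatrix}.\tag{2.3}$$
Write $\Lambda=e^{2\pi(z+a)}$, with the branch $a=\int_{\mathbb T}qm$ when $m$ is finite. Differentiation of the monodromy gives
$$\partial_xG=[z\sigma+U,G],\qquad\partial_va=\tfrac12\int_{\mathbb T}\operatorname{tr}(GU(v)),\qquad a'=\int_{\mathbb T}(G_{11}-1).\tag{2.4}$$
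Extend $G$ by $G(-\bar z)=\epsilon_\nu G(z)^*\epsilon_\nu$, where $\epsilon_\nu=\operatorname{diag}(1,-\nu)$. The first identity in (2.4) persists, and it gives
$$G_{12}=2(2z-\partial_x)^{-1}(qG_{11}).\tag{2.5}$$

Put $\mathcal Ea=\frac12\int_{\mathbb T}\operatorname{tr}(GU)$, which is the derivative of $a$ under scaling of $U$. With $h_k=(2z-ik)^{-1}$ we have $a_2=\nu\sum h_k|\hat q(k)|^2$. For real $z$, set
$$Q_z=\sum_k\frac{k^2}{4z^2+k^2}|\hat q(k)|^2=\mathcal M-2\nu z\operatorname{Re}a_2(z).\tag{2.6}$$

## 3. Deterministic and Probabilistic Lemmata

### 3.1. Deterministic Lemmata

For $w>0$ and $c\in\mathbb C$, consider the vector field and the matrix
$$Y_{c,w}(q)=2cG_{12}(w)+2\bar cG_{12}(-w),\qquad P(z)=\frac{cG(w)}{w-z}-\frac{\bar cG(-w)}{w+z}.\tag{3.1}$$
By (2.4), this field is Hamiltonian: $\partial_t\hat q(k)=8i\nu\,\partial\operatorname{Im}(ca(w))/\partial\overline{\hat q(k)}$. To a rotation field $ibq$, $b\in\mathbb R$, attach $P=ib\sigma/2$.

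By a *flow* we mean a finite sum $Y$ of such fields. We write $P_Y$ for its matrix, $\Phi^Y_t$ for its solution map, $YF$ for the derivative of $F$ along it, and $\Delta F$ for the increment of $F$ along a trajectory. The main examples are
$$H_\kappa=Y_{i\kappa^3,\kappa}-4i\kappa^2q,\qquad X_\kappa=H_{2\kappa}-H_\kappa.$$

The first identity in (2.4) gives $YU=\partial_xP_Y-[z\sigma+U,P_Y]$. Hence $\partial_t\psi=P_Y\psi$ transports solutions of (2.2), $\mathcal D(z)$ is conserved, and $YG(z)=[P_Y(z),G(z)]$. Consequently the flows commute, conserve $a(z)$ and $\mathcal M$, and satisfy $YP_{\tilde Y}-\tilde YP_Y=[P_Y,P_{\tilde Y}]$. Define
$$\vartheta_Y(z)=\int_{\mathbb T}(P_{11}+P_{12}m),\qquad\omega_Y(z)=\tfrac12\int_{\mathbb T}\operatorname{tr}(GP'),\qquad\Sigma(z)=\int_{\mathbb T}\frac{nm'}{1-mn},$$
where $P=P_Y$. These quantities are rotation invariant, and $\vartheta_Y$ is the time derivative of $\int_{\mathbb T}\log\psi_1^+$ for the transported Floquet solution. We have
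$$Y\vartheta_{\tilde Y}=\tilde Y\vartheta_Y,\qquad\vartheta_Y'=\omega_Y+Y\Sigma,\qquad Y\omega_{\tilde Y}=\tilde Y\omega_Y.\tag{3.2}$$
The first identity holds because the two transports commute. For the second, note that
$$\frac{\det((\psi^+)',\psi^-)}{\det(\psi^+,\psi^-)}=(\log\psi_1^+)'-\frac{nm'}{1-mn}$$
has time derivative $\frac12\operatorname{tr}(GP')$. The third follows from the first two.

**Lemma 3.1.** *For $z\ge\frac12$, $j\ge1$ and $0\le x-y\le1/z$,*
$$|T_j(x,y)|\le\big(C\|q\|_z(z(x-y))^\gamma\big)^j.$$
*Moreover, $\|q+v\|_z\lesssim\|q\|_z+z^{-1}\|v\|_{L^\infty}$, $\|q\|_z\lesssim z^{-1/2}\|q\|_{L^2}$, and $\|q\|_{\tilde z}\le(z/\tilde z)^\gamma\|q\|_z$ for $\tilde z\ge z$.*

*Proof.* The first bound is Lyons' extension argument [19]. Let $b_j$ be the best constant in $|T_j(x,y)|\le b_j(z(x-y))^{j\gamma}$. Apply Chen's relation $T_j(x,y)=\sum_iT_i(x,w)T_{j-i}(w,y)$ under repeated bisection. Since $4\gamma>1$, this gives $b_j\le C\sum_{0<i<j}b_ib_{j-i}$ for $j\ge4$, and the bound on Catalan numbers concludes. For $q+v$, expand the iterated integrals and cut them at the factors $U(v)$. The last two bounds are immediate. ∎

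**Lemma 3.2.** *There is $c_0>0$ with the following property. Let $q,r\in L^2$ be arbitrary, $|z|\ge\frac12$ and $|\arg z|\le\frac\pi4$. Suppose that $|T(x,y)-1|\le\lambda\le c_0$ for $0\le x-y\le1/|z|$. Then $|\Lambda|\ge e^{|z|}$ and $|m|+|n|+|a/z|\lesssim\lambda$. A variation $\dot U$ produces variations $|\dot m|+|\dot n|\lesssim|z|^{-1}\|\dot U\|_{L^\infty}$.*

*Proof.* Write $T^z=TW$, so that $\partial_xW=zT^{-1}\sigma TW$. Then $T^z(x,y)=e^{z(x-y)\sigma}+O(\lambda)$ for $0\le x-y\le1/|z|$. Over an interval of length between $1/(2|z|)$ and $1/|z|$, the induced Möbius map takes a disc $|m|\le C\lambda$ into itself. The period map therefore has a fixed point there.

For the corresponding solution,
$$\int_y^xqm=\log\frac{\psi_1(x)}{\psi_1(y)}-z(x-y)=O(\lambda)$$
on these intervals. This identifies it as $\psi^+$ and bounds $a$ and $\Lambda$. Linearizing (2.3) gives
$$\dot m(x)=\int_{-\infty}^x\frac{\psi_1(y)^2}{\psi_1(x)^2}(\dot r-m^2\dot q)(y)\,dy,\tag{3.3}$$
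and the kernel is $O(e^{-|z|(x-y)})$. The argument for $n$ runs in the opposite direction. ∎

**Lemma 3.3.** *Let $z\ge\frac12$, $\lambda=C\|q\|_z$ and $\|v\|_{(z)}=\|\langle D/z\rangle^{-\beta}v\|_{L^2}$. For $j\ge1$,*
$$\|G_j\|_{L^\infty}+|a_j'|+z^{-1}|a_j|\lesssim\lambda^j,\qquad z\|\partial_vG_j\|_{L^2}+z|\partial_va_j'|+|\partial_va_j|\lesssim\lambda^{j-1}\|v\|_{(z)}.$$
*The series for $G$ and $a$ converge if $\lambda<1$. Whenever Lemma 3.2 applies, $|\mathcal Ea|\lesssim z(1+\lambda)^4$.*

Note that $a_j=0$ for odd $j$, and that $G_j$ is diagonal for even $j$ and off-diagonal for odd $j$.

*Proof.* By Lemma 3.1, Lemma 3.2 applies to $\epsilon U$ for all complex $|\epsilon|\le1/\lambda$. Its proof also shows that $m$, $n$ and $\log\psi_1^+$ have increments $O((z|x-y|)^\gamma)$ for $|x-y|\le1/z$. Since $\gamma>\beta$, we get $\|\langle D/z\rangle^\beta G\|_{L^2}\lesssim1$.

For $\varphi\in L^2$, let $\mathcal R\varphi(y)=\int_y^\infty\psi_1(y)^2\psi_1(x)^{-2}\varphi(x)\,dx$. Both $F=\mathcal R\varphi$ and $F=m^2\mathcal R\varphi$ satisfy
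$$\|F\|_{L^2}\lesssim z^{-1}\|\varphi\|_{L^2},\qquad\|F(\cdot+\ell)-F\|_{L^2}\lesssim(z\ell)^\gamma z^{-1}\|\varphi\|_{L^2}\quad(0<\ell\le1/z).$$
By (3.3) and duality, $\|\dot m\|_{L^2}\lesssim z^{-1}\|\dot U\|_{(z)}$. The same holds for $n$, and hence for $G$. Now use (2.4) and Cauchy's estimates in $\epsilon$.

For the last claim, cut $\mathbb T$ into intervals of length about $1/\tilde z$, where $\tilde z=Cz(1+\lambda)^4$. Then $\|q\|_{\tilde z}$ is small. On each interval, $T^{-1}GT$ is bounded and has Lipschitz constant $O(z)$, while $\int_y^xT^{-1}UT=T^{-1}\sum_jjT_j=O(1)$. After integration by parts, each interval contributes $O(1)$ to $\mathcal Ea$. ∎

**Lemma 3.4.** *Fix a flow $Y$ and $R,t_*>0$. Consider data in $L^2$ with $\sup_{[0,2\pi]}|T(x,0)|\le R$ and $|\mathcal D(w)|\ge3$ for each $w$ occurring in $Y$. Their solutions are global. For $|t|\le t_*$, the map $\Phi^Y_t$ is Lipschitz for $d$, and $\Phi^Y_tq$ is a rotation of $q+v$ with $\|v\|_{L^\infty}\le C|t|$. The constants depend only on $Y,R,t_*$.*

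*Proof.* We may remove the rotation from $Y$. We first bound $\|G(w)\|_{L^1}$ in terms of the conserved quantity $\mathcal D(w)$.

If $\nu=-1$, then $|T^w(x+2\pi,x)|\le e^{2\pi w}$, so $G$ is bounded.

If $\nu=1$, then $J=|\psi_1|^2-|\psi_2|^2$ satisfies $\partial_xJ=2w|\psi|^2$. Hence $\pm J^\pm>0$ for $\psi^\pm$, and $\int_0^{2\pi}|\psi^\pm|^2/|J^\pm|=w^{-1}\log|\Lambda|$. Since $|\det(\psi^+,\psi^-)|\ge|J^+J^-|^{1/2}$, we have
$$|G|\lesssim\frac{|\psi^+|^2}{|J^+|}+\frac{|\psi^-|^2}{|J^-|}.$$

In both cases $\|q(t)-q(0)\|_{L^1}\le C|t|$, and Gronwall's inequality in $x$ bounds $T$. Writing $T^w=TW$ as above, we see that $G(w)$ is a bounded Lipschitz function of $T(\cdot,0)\in C([0,2\pi])$ on the sets in question. Apply Gronwall's inequality to $\partial_tq=Y(q)$ and $\partial_tT(x,0)=P(x;0)T(x,0)-T(x,0)P(0;0)$. ∎

The next lemma involves
$$\Upsilon(z)=2z^2+4za+2a^2,\qquad\mathcal J(z)=\mathcal Ea-2a-2aa'.$$
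Note that $\Upsilon$ is conserved.

**Lemma 3.5.** *The flows preserve boundedness in $H^{s_*}$, uniformly in $Y$ and $t$. For $q\in H^{s_*}$, $\Phi_t^{H_\kappa}q\to\Phi_tq$ in $H^{1/6}$, locally uniformly in $t$. Where Lemma 3.2 applies, $\vartheta_{H_\kappa}$ and $\omega_{H_\kappa}$ converge, uniformly on bounded sets of $H^{s_*}$, to limits satisfying*
$$\omega_\infty=i\Upsilon'+2i\mathcal J,\qquad\lim_{z\to\infty}(\vartheta_\infty-i\Upsilon)=-2i\nu\mathcal M.\tag{3.4}$$

*Proof.* Let $z\gg1+\mathcal M$. By Lemmata 3.1 and 3.2 and (2.3), $\|m\|_{L^\infty}+\|n_1\|_{L^\infty}\lesssim(\mathcal M/z)^{1/2}$ and $\|m\|_{L^2}\lesssim\mathcal M^{1/2}/z$. Since $a-a_2=\int_{\mathbb T}n_1qm^2$, (2.6) gives $|\Delta Q_z|\lesssim\mathcal M^2/z$. Integration against $z^{2s_*-1}dz$ proves the first claim, as in [17].

Bounded sets of $H^{s_*}$ are precompact in $L^3$. By (2.3), $2\kappa m(\kappa)\to r$ and $2\kappa n(\kappa)\to-q$ in $L^3$, uniformly on such sets. Thus $\kappa^2(G_{11}(\pm\kappa)-1)\to-qr/2$ in $L^{3/2}$. Inserting this in (2.5), we find $H_\kappa(q)\to iq_{xx}-2iq^2r$ in $H^{-2}$. Likewise, in $H^{-1}$, the matrix $P=P_{H_\kappa}$ satisfies
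$$P_{11}\to2iz^2-iqr,\qquad P_{12}\to2izq+iq_x,\qquad P'\to2i(2z\sigma+U).$$

By Arzelà–Ascoli, subsequences of $\Phi_t^{H_\kappa}q$ converge to distributional solutions of (2.1) in $C(\mathbb R;H^{1/6})$. Such solutions are uniquely determined by their data, by Guo, Kwon and Oh [12]. Finally, (2.3) and (2.4) give
$$\vartheta_\infty=i\Big(2z^2-2\nu\mathcal M+4za+\int_{\mathbb T}q^2m^2\Big),\qquad\omega_\infty=4iz(1+a')+2i\mathcal Ea,$$
which imply (3.4). ∎

### 3.2. Probabilistic Lemmata

Formally, $d\mu=e^{-Q}dq$ up to normalization, where $Q=\sum f_k|\hat q(k)|^2$. As a function of $k^2$, $f_k$ is analytic off $(-\infty,-1]$ and grows with exponent $p-\beta<1$. Cauchy's formula gives
$$f_k=f_0+\int_{1/2}^\infty\frac{k^2}{4z^2+k^2}\varpi(z)\frac{dz}z,\qquad|\varpi(z)|\lesssim(4z^2-1)^{-\beta}(1+z/N)^{2p},\tag{3.5}$$
with $\varpi$ real. If $\beta=0$, then $\varpi=0$ for $z<N/2$. Along a flow, define the improper integral
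$$\Delta Q=\int_{1/2}^\infty\Delta Q_z\,\varpi(z)\frac{dz}z.$$
It depends only on the endpoints. By (2.6), $\Delta Q_z=2\nu z\operatorname{Re}\Delta(a-a_2)(z)$ when $a(z)$ is defined.

**Lemma 3.6.** *This integral converges. Let $E\subset H^{s_*}$ be a Borel set on which $|\mathcal D(w)|\ge3$ for each $w$ occurring in $Y$. If $\Delta Q\le M$ along $\Phi_1^Y$ on $E$, then $\mu(E)\le e^M\mu(\Phi_1^YE)$.*

*Proof.* We first show that $YQ=2\operatorname{Re}\langle f(D)q,Y(q)\rangle$ extends continuously to $H^{s_*}$. Rotations contribute nothing. Insert (2.5) and
$$(\pm2w-ik)^{-1}=ik\langle k\rangle^{-2}+O(\langle k\rangle^{-2}).$$
Since $f$ has order $2s_0+1<2$, the remainder is continuous on $L^2$. The main term is $\langle q,i[g(D),b]q\rangle$, where $g_k=f_kk\langle k\rangle^{-2}$ and $b=8\operatorname{Re}(cG_{11}(w))\in H^{1+s_*}$. Now $|g_k-g_l|\lesssim|k-l|^{2s_0}$, and $\sum|k|^{2s_0}|\hat b(k)|<\infty$ by the choice of $s_*$. This proves continuity.

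The same symbol bounds hold uniformly when (3.5) is truncated at $z\le Z$. Dominated convergence gives $\Delta Q=\int_0^1YQ\,dt$.

We may take $E$ compact. Let $\Phi^L$ be the time one map of the Hamiltonian restricted to the modes $|k|\le L$, with the other modes fixed. Liouville's theorem gives $\mu(\Phi^LE)=\int_Ee^{-\Delta Q^L}d\mu$, where $Q^L$ is the truncated form. The field $Y$ is locally Lipschitz on $H^{s_*}$, so the truncated trajectories converge uniformly on $E$. Hence $\Delta Q^L\to\Delta Q$ uniformly and $\limsup_L\mu(\Phi^LE)\le\mu(\Phi^Y_1E)$. ∎

For a Gaussian polynomial $F$, the Poincaré inequality and hypercontractivity [11] give, for every $A<\infty$,
$$\|F-\mathbb EF\|_{L^A(\mu)}\lesssim_{A,\deg F}\Big\|\sup_{Q(v)\le1}|\partial_vF|\Big\|_{L^2(\mu)}.\tag{3.6}$$
If $Q(v)\le1$, then $\|v\|_{H^{-\beta}}\lesssim1$ and $\|v\|_{(z)}\lesssim z_N^\beta$.

We also use a consequence of the difference characterization of $H^b$. Let $F$ be a random function on an interval $I$, $|I|\le2$, and let $0\le b<g\le\frac12$. If $\|F(x)\|_{L^2(\mu)}\le B$ and $\|F(x)-F(y)\|_{L^2(\mu)}\le B(|x-y|/|I|)^g$, then
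$$\mathbb E\|1_IF\|_{H^b}^2\lesssim B^2|I|^{1-2b}.\tag{3.7}$$

**Lemma 3.7.** *For $z\ge\frac12$, all $L^A(\mu)$ norms of $\|q\|_z$ are $O(z^\eta e_z)$. Moreover, $d(q^N,q^{N'})\to0$ in probability as $N,N'\to\infty$, even if the two regularizations use different values of $p$.*

*Proof.* Put $\gamma_0=\frac12-\beta>\beta$. We claim that
$$\|T_j(x,y)\|_{L^A(\mu)}\lesssim|x-y|^{j\gamma_0},\qquad j\le3.$$
The means vanish for odd $j$. Since the covariance is real and even, $\mathbb ET_2=\frac\nu2\mathbb E|\int_y^xq|^2$ times the identity, which has the required size. Also
$$\partial_vT_j(x,y)=\sum_{i<j}\int_y^xT_i(x,w)U(v)(w)T_{j-1-i}(w,y)\,dw.$$
Induction using Chen's relation, (3.6) and (3.7) proves the claim.

Kolmogorov's chaining argument, applied successively to $j=1,2,3$, bounds the moments of $\|q\|_{1/2}$. This settles $z\le N$ by Lemma 3.1. For $z\ge N$, use $\|q\|_z\lesssim z^{-1}\|q\|_{L^\infty}$. By Sobolev embedding, the moments of $\|q\|_{L^\infty}$ are $O(N^{1/2+\beta+\eta})$.

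For $N\le N'$, the standard deviations of the $k$th coefficients differ by $O(N^{-\eta}\langle k\rangle^{\beta+\eta})$. The same induction bounds the $L^A$ norm of the difference of the two $T_j(x,y)$ by $CN^{-\eta}|x-y|^{j\gamma_0-\eta}$. By Lemma 3.1, $T$ is approximated within $O(K^{1-4\gamma})$ by products of $1+T_1+T_2+T_3$ over a partition of mesh $1/K$, with a constant controlled by $\|q\|_{1/2}$. Together with equicontinuity, this gives uniform convergence of $T$ in probability. Convergence in $H^s$ is clear. ∎

We say that a statement holds *with overwhelming probability* if it fails with probability $O(\kappa^{-A})$ for every $A$. Define
$$\Gamma=2\kappa\big(G(2\kappa)-G(-2\kappa)\big)-\kappa\big(G(\kappa)-G(-\kappa)\big),\qquad\Xi(x,y)=\int_y^xT(w,y)^{-1}\Gamma(w)T(w,y)\,dw.$$

**Lemma 3.8.** *Let $0<\theta<1$. With overwhelming probability, $|\Xi(x,y)|\le\kappa^{-3\delta_0/4}$ whenever $0\le x-y\le\kappa^{-\theta}$.*

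*Proof.* We prove by induction on $j$ that, for $0\le x-y\le1$,
$$\|\Xi_j(x,y)\|_{L^A(\mu)}\lesssim_{j,A}\kappa^{-\delta_0}|x-y|^{1/4}.\tag{3.8}$$

The mean of $\Xi_j$ vanishes. Indeed, its off-diagonal entries have mean zero by rotation invariance. Its diagonal entries are imaginary, since $\Gamma$ takes values in $\mathfrak{su}(2)$ or $\mathfrak{su}(1,1)$. Their mean is real, since $\Xi(\bar q)=\overline{\Xi(q)}$ and $\mu$ is invariant under conjugation.

We now apply (3.6). Write $T=T(w,y)$, whose inverse is its adjugate, and $I=[y,x]$. Then
$$\partial_v\Xi(x,y)=\int_I[\Xi(x,y)-\Xi(w,y),\,T^{-1}U(v)T]\,dw+\int_IT^{-1}(\partial_v\Gamma)T\,dw.$$
There are three contributions to the part of degree $j$.

- The first integral involves only $\Xi_i$ with $i<j$. We have $\Xi(w,y)-\Xi(\tilde w,y)=T(\tilde w,y)^{-1}\Xi(w,\tilde w)T(\tilde w,y)$. The induction hypothesis and (3.7), with $g=\frac14$ and $b=\beta$, give $\kappa^{-\delta_0}|I|^{1/2-\beta}$.
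- By (2.5), $\Gamma_0=0$ and $\Gamma_1=\varphi(D)U$ with $|\varphi(k)|\lesssim\min(1,k^2/\kappa^2)$. Thus $\|\partial_v\Gamma_1\|_{H^{-\beta-\delta_0}}\lesssim\kappa^{-\delta_0}$. Using (3.7) with $b=\beta+\delta_0<\frac14$ gives $\kappa^{-\delta_0}|I|^{1/2-\beta-\delta_0}$.
- For $i\ge2$, Lemma 3.3 gives $\|\partial_v\Gamma_i\|_{L^2}\lesssim_i\kappa_N^\beta\|q\|_\kappa^{i-1}$. By Lemma 3.7, this contributes $\kappa^{2\beta-1/2+\eta}|I|^{1/2}$.

This proves (3.8). For $|I|\le\kappa^{-\theta}$, Lemmata 3.1, 3.3 and 3.7 give $|\Xi_j|\le\kappa(C\kappa^{-\theta/4})^j$ for all $j$, with overwhelming probability. Thus only $j\lesssim1/\theta$ matter. Apply (3.8) on a grid of mesh $\kappa^{-2}$, and use $|\Gamma|\lesssim\kappa$ between grid points. ∎

## 4. Global Theory Modulo Phase

### 4.1. Basic Setup

Let $\theta>0$ be a small number, to be fixed in Proposition 4.2. For dyadic $z$, put
$$R_z=\int_z^{2z}\operatorname{Re}(a-a_2)(w)\,\varpi(w)\,dw,\qquad\bar R_z=\mathbb E\int_z^{2z}\operatorname{Re}a_4(w)\,\varpi(w)\,dw.$$
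We call $q$ *$\kappa$-good* if it satisfies the following rotation invariant conditions.

- **(G1)** $\|q\|_{H^{s_1}}\le\kappa^\theta$, and $\|q\|_z\le z^{2\eta}e_z$ for all $z\ge\kappa^\theta$.
- **(G2)** $|R_z-\bar R_z|\le z^{-\delta_0}$ for all dyadic $z\ge\kappa^\theta$.
- **(G3)** For dyadic $K\in[\kappa^\theta,\kappa]$, $x_i=i/K$ and $l\le2\pi K$,
$$\Big|\sum_{i<l}\arg T_{11}(x_{i+1},x_i)\Big|+\Big|\sum_{i<l}T_{12}(x_{i+1},x_i)-\int_0^{x_l}q\Big|\le K^{-\delta_0}.$$
- **(G4)** $|\Xi(x,y)|\le\kappa^{-\delta_0/2}$ for $0\le x-y\le\kappa^{-\theta}$.

In particular, (G1) gives $|T(x,y)-1|\lesssim|x-y|^{1/4}$ for $|x-y|\le\kappa^{-\theta}$. Let $\mathcal G_\kappa$ be the set of $q$ such that $q+v$ is $\kappa$-good whenever $\|v\|_{L^\infty}\le\kappa^{-2}$.

**Lemma 4.1.** *We have $q\in\mathcal G_\kappa$ with overwhelming probability.*

*Proof.* We first verify the conditions for $q$ itself, with a small power to spare. Lemmata 3.7 and 3.8 give (G1) and (G4).

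For (G2), Lemmata 3.3 and 3.7 and (3.6) show that $a_4-\mathbb Ea_4$ has moments $O(z^{3\eta}z_N^\beta e_z^3)$. Under (G1), the remainder $a-a_2-a_4$ is $O(z^{1+12\eta}e_z^6)$. By (3.5), for $z\ge1$,
$$z|\varpi(z)|\,(z_N^\beta e_z^3+ze_z^6)\lesssim z_N^{2\beta-1/2}(z/z_N)^{-2(1+\beta-p)}\le z^{-4\delta_0}.\tag{4.1}$$
A union bound over dyadic $z$ gives (G2).

Up to errors $O(K\|q\|_K^4)$, the expressions in (G3) are $\sum\operatorname{Im}(T_2)_{11}$ and $\sum(T_3)_{12}$. Both have mean zero. On each cell their gradients have size $O(K^{-\gamma})$ and are $\gamma$-Hölder at the scale $1/K$, in $L^2(\mu)$. Hence the gradients have $H^\beta$ norm $O(K^{\beta-\gamma})$. Since $\gamma-\beta\ge4\delta_0-\eta$, (3.6) gives (G3).

Now add $v$. Lemma 3.1 and $e_z\ge1/z$ preserve (G1). By (2.4), Lemma 3.3 and (4.1), whenever $\|q\|_z\lesssim z^{2\eta}e_z$ and $z$ is large,
$$|\partial_vR_z|\lesssim z^{-3\delta_0}\|v\|_{L^\infty}.\tag{4.2}$$
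This preserves (G2). Finally, $T(x,y)$ changes by $O(\kappa^{-2}|x-y|)$ on the intervals in question, and $G(\pm\kappa)$, $G(\pm2\kappa)$ change by $O(\kappa^{-3})$. This preserves (G3) and (G4). ∎

### 4.2. Estimate on a Single Flow

Fix $t_*\ge1$ and a dyadic $\zeta\ge2$. Let $\mathcal K(\lambda)$ be the set where $|T(x,y)-1|\le\lambda$ for $0\le x-y\le1/\zeta$, and put $\mathcal K=\mathcal K(c_0)$. On $\mathcal K$, $T$ is bounded on $[0,2\pi]$ and Lemma 3.2 applies for all $z\ge\zeta$. In particular $|\mathcal D(z)|\ge3$ there.

The parameter $\xi$ will range over the numbers $3\cdot2^j\zeta$, $j\ge0$. For a trajectory of $Y$ in $\mathcal K$, put
$$\Theta(t)=\operatorname{Im}\int_0^t\vartheta_Y(\xi)\,dt'.$$

**Proposition 4.2.** *Let $\theta$ be small in terms of $\alpha,p,s,s_1$, and let $\kappa\ge\kappa_1(\zeta,\xi,t_*)$. Let $Y=X_\kappa$, or $Y=Y_{c,w}$ with $\kappa\le w<2\kappa$ and $|c|\le w^{3/2}$. Suppose that $q\in\mathcal K(c_0/2)$, $|t|\le t_*$, and the trajectory is $\kappa$-good between times $0$ and $t$. Then it stays in $\mathcal K$, and*
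$$d(\Phi_t^Yq,\,e^{2i\Theta(t)}q)\le\kappa^{-\theta},\qquad|\Delta Q|\le\kappa^{-\theta\delta_0/2}.$$

*Proof.* The constants $\delta_1,\delta_2,\delta_3>0$ below do not depend on $\theta$. Let $\Psi_z(x,t)$ solve (2.2) and $\partial_t\Psi_z=P(z)\Psi_z$, with $\Psi_z(0,0)=1$. For $0\le x\le2\pi$, put
$$W=\Psi_0^{-1}\Psi_\xi,\qquad S=\Psi_0^{-1}\sigma\Psi_0,\qquad B(x,t)=\Psi_0(x,t)\Psi_0(x,0)^{-1}.$$
By a continuity argument, we may assume that the trajectory lies in $\mathcal K$, that $|B|\le2$, and that $\|W(t)\|_{L^\infty}\le2\|W(0)\|_{L^\infty}$. The estimates below improve all three assumptions.

**Step 1: $B$ is almost diagonal.** We have
$$\partial_xW=\xi SW,\qquad\partial_tW=\Psi_0^{-1}(P(\xi)-P(0))\Psi_0W.$$
For $Y=X_\kappa$, (3.1) and (G1) give $P(\xi)-P(0)=i\xi\Gamma+O(\kappa^{-1/4})$. For $Y=Y_{c,w}$, this difference is $O(\kappa^{-1/2})$. Summing (G4) over $O(\kappa^\theta)$ intervals, we obtain in both cases
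$$\int_0^x\Psi_0^{-1}(P(\xi)-P(0))\Psi_0=O(\kappa^{-\delta_0/4}).$$
Since $W$ is Lipschitz in $x$, integration by parts gives $\partial_t\int_y^xW=O(\kappa^{-\delta_0/4})$. Averaging over intervals of length $\kappa^{-\delta_0/8}$ gives $W(t)-W(0)=O(\kappa^{-\delta_0/8})$.

By (G1), $S$ is $\frac14$-Hölder at scales below $\kappa^{-\theta}$. Comparing $\partial_xW$ with difference quotients of step $\kappa^{-\delta_0/10}$ gives $S(t)-S(0)=O(\kappa^{-\delta_1})$, with $\delta_1=\delta_0/40$. Thus $B^{-1}\sigma B=\sigma+O(\kappa^{-\delta_1})$. Since $B$ lies in $SU(2)$ or $SU(1,1)$,
$$B(x,t)=e^{i\phi(x)\sigma}+O(\kappa^{-\delta_1})$$
for a real function $\phi$.

**Step 2: the phase is almost constant.** Let $\tilde q=\Phi_t^Yq$. Its transfer matrix is $\tilde T(x,y)=B(x)T(x,y)B(y)^{-1}$, so
$$\tilde T_{11}(x_{i+1},x_i)=e^{i(\phi(x_{i+1})-\phi(x_i))}T_{11}(x_{i+1},x_i)+O(\kappa^{-\delta_1}).$$
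Take $K\sim\kappa^{\delta_1/2}$, add the arguments, and apply (G3) to $q$ and $\tilde q$. This gives
$$e^{i(\phi(x_l)-\phi(0))}=1+O(K^{-\delta_0}+K\kappa^{-\delta_1}).$$
Within a cell, $B$ varies by $O(K^{-1/4})$. Hence, with $\phi=\phi(0)$,
$$B(x,t)=e^{i\phi\sigma}+O(\kappa^{-\delta_2}).\tag{4.3}$$
In particular, $\tilde T$ is within $O(\kappa^{-\delta_2})$ of the transfer matrix of $e^{2i\phi}q$.

Now use the second part of (G3) with $K\sim\kappa^{\delta_2/2}$. It gives $\int_0^x(\tilde q-e^{2i\phi}q)=O(\kappa^{-\delta_3})$ uniformly in $x$. Therefore
$$\|\tilde q-e^{2i\phi}q\|_{H^{-1}}\lesssim\kappa^{-\delta_3}.\tag{4.4}$$

**Step 3: conclusion.** By (4.3) and Step 1, $\Psi_\xi(x,t)=e^{i\phi\sigma}\Psi_\xi(x,0)+O(\kappa^{-\delta_2})$. Hence the transported Floquet solution at $z=\xi$ satisfies
$$\psi_1^+(x,t)/\psi_1^+(x,0)=e^{i\phi}+O(\kappa^{-\delta_2}).$$
The integral $\int_0^t\vartheta_Y(\xi)$ is the spatial mean of a continuous logarithm of this ratio. Thus $e^{i\Theta}=e^{i\phi}+O(\kappa^{-\delta_2})$. Interpolate (4.4) with the $H^{s_1}$ bound in (G1). For small $\theta$, this proves the estimate for $d$.

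In $\Delta Q$, the range $z\lesssim\kappa^\theta$ contributes $O(\kappa^{6\theta-\delta_3})$, by (4.4), (G1) and conservation of $\mathcal M$. The remaining range equals $2\nu\sum\Delta R_z$, which is $O(\kappa^{-\theta\delta_0})$ by (G2). ∎

### 4.3. Iteration over Scales

For $\kappa\ge\kappa_0$, put
$$\mathbf q_\kappa(t)=\Phi_t^{H_\kappa-H_{\kappa_0}}q^N,\qquad\mathbf q(t)=\Phi_{-t}^{H_{\kappa_0}}\Phi_tq^N.$$
For $q^N\in\mathcal K$ and fixed $N$, Lemma 3.5 gives $\mathbf q_\kappa\to\mathbf q$ in $H^{1/6}$, locally uniformly in time. When these trajectories stay in $\mathcal K$, let $\Theta_\kappa$ be the phase of $\mathbf q_\kappa$. Its limit is
$$\Theta_\infty(t)=\operatorname{Im}\int_0^t(\vartheta_\infty-\vartheta_{H_{\kappa_0}})(\xi;\mathbf q(t'))\,dt'.$$
Write $\tilde{\mathbf q}_\kappa=e^{-2i\Theta_\kappa}\mathbf q_\kappa$ and $\tilde{\mathbf q}=e^{-2i\Theta_\infty}\mathbf q$.

**Proposition 4.3.** *Given $\varepsilon>0$ and $t_*$, there are $\zeta$ and $\kappa_0$ such that, for each $N$, there is an event $\Omega_0$ of probability at least $1-\varepsilon$ with the following properties for $|t|\le t_*$.*

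*(a) On $\Omega_0$, $\mathbf q_\kappa(t)$ and $\mathbf q(t)$ lie in $\mathcal K$. The transfer matrix of $\mathbf q(t)$ satisfies*
$$|T(x,y)-1|\lesssim z^{\beta-1/2+2\eta}\qquad(0\le x-y\le1/z,\ z\ge\kappa_0).\tag{4.5}$$

*(b) On $\Omega_0$, for each $\xi$ and all $\kappa\ge\kappa_1(\zeta,\xi,t_*)$, we have $d(\tilde{\mathbf q}_\kappa(t),\tilde{\mathbf q}(t))\lesssim\kappa^{-\theta}$.*

*(c) $\mathbb P(\Omega_0\cap\{\mathbf q(t)\in E\})\le(1+\varepsilon)\mu(E)$ for all Borel sets $E$.*

*(d) For each $w\ge\kappa_0$ there is $\Omega_w\subset\Omega_0$ with $\mathbb P(\Omega_0\setminus\Omega_w)\lesssim_Aw^{-A}$ for all $A$. On $\Omega_w$, (a) and (c) hold for $\Phi_1^{Y_{c,w}}\mathbf q_\kappa(t)$, $\kappa\ge w$, and for $\Phi_1^{Y_{c,w}}\mathbf q(t)$, whenever $|c|\le w^{3/2}$. In (4.5) we then take $z\ge w/2$.*

*Proof.* By Lemma 3.7, choose $\zeta$ so that $q^N\in\mathcal K(c_0/4)$ with probability at least $1-\varepsilon/2$. Take $\kappa_0$ large and, for now, $\xi=3\zeta$.

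We argue by induction on $\kappa$. Suppose that, on the event constructed so far and for all $|t|\le t_*$, $\mathbf q_\kappa(t)$ was obtained from $q^N$ through steps satisfying the conclusions of Proposition 4.2. The errors are summable over dyadic scales. Hence $\mathbf q_\kappa(t)\in\mathcal K(c_0/3)$, and the accumulated $|\Delta Q|$ is $O(\kappa_0^{-\theta\delta_0/2})$.

Consider the points $\Phi_{t'}^{X_\kappa}\mathbf q_\kappa(t)$, with $(t,t')$ on a grid of mesh $\kappa^{-6}$ in $[-t_*,t_*]^2$. Modulo rotations, all the flows involved have $L^\infty$ speed $O(\kappa^3)$ while they remain in $\mathcal K$. They also commute. So if a grid point lies in $\mathcal G_\kappa\cap\mathcal K(c_0/2)$, all points in the adjacent cells are $\kappa$-good.

Fix a grid value of $t$, and advance $t'$ from $0$ in either direction. As long as the earlier grid points lie in $\mathcal G_\kappa$, Proposition 4.2 applies up to the next one. That point therefore lies in $\mathcal K(c_0/2)$, and the total $\Delta Q$ from $q^N$ to it is at most $1$. By Lemma 3.6, the probability that it is the first point outside $\mathcal G_\kappa$ is at most $e\,\mu(\mathcal G_\kappa^c)$. The same bound holds at $t'=0$.

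There are $O(\kappa^{12})$ grid points. By Lemma 4.1, after discarding probability $O(\kappa^{-A})$, every $\Phi_{t'}^{X_\kappa}\mathbf q_\kappa(t)$ is $\kappa$-good. Proposition 4.2 now applies for all $t,t'$. Since $\mathbf q_{2\kappa}(t)=\Phi_t^{X_\kappa}\mathbf q_\kappa(t)$, the induction is complete. The discarded probabilities sum to at most $\varepsilon/2$.

By the first identity in (3.2), phases add under this composition. Thus $d(\tilde{\mathbf q}_{2\kappa},\tilde{\mathbf q}_\kappa)\le\kappa^{-\theta}$. The same argument applies to any $\xi$ once $\kappa\ge\kappa_1$, because goodness does not involve $\xi$. This proves (b).

For (4.5), take $\kappa$ to be the largest dyadic number with $\kappa^\theta\le z$. Combine (G1) for $\mathbf q_\kappa(t)$ with (b) for $\xi=3\zeta$. Lemma 3.6 gives (c) for each $\mathbf q_\kappa(t)$. The bound passes to the limit for open sets, and hence for Borel sets.

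For (d), insert the flow $Y_{c,w}$ as one additional step at the dyadic scale $\kappa\le w<2\kappa$. From that step on, include $\operatorname{Re}c$ and $\operatorname{Im}c$ among the grid variables. The grids still have polynomial size. Additional exceptional events occur only at scales above $w/2$, so their total probability is $O(w^{-A})$. ∎

*Proof of Theorem 2(i).* Call a family of random paths *Cauchy on $\Omega_0$* if the uniform distance between its $N$th and $N'$th members, multiplied by the indicators of the two events $\Omega_0$, tends to zero in probability.

Fix $\kappa$ and $\xi$. On $\mathcal K$, the functions $G(\xi)$, $m(\xi)$, $a(\xi)$ and $\vartheta_{H_\kappa}(\xi)$ are Lipschitz for $d$, as in the proof of Lemma 3.4. By Lemmata 3.4 and 3.7, $\tilde{\mathbf q}_\kappa$ is Cauchy on $\Omega_0$. By (b), so is $\tilde{\mathbf q}$. By Lemma 3.4, so is $\Phi_t^{H_{\kappa_0}}\tilde{\mathbf q}(t)$. Finally,
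$$e^{4i\nu\mathcal Mt}\Phi_tq^N=e^{i\phi_N(t)}\,\Phi_t^{H_{\kappa_0}}\tilde{\mathbf q}(t),\qquad\phi_N(t)=2\Theta_\infty(t)+4\nu\mathcal Mt.\tag{4.6}$$
Since $\varepsilon$ and $t_*$ are arbitrary, the theorem follows. ∎

## 5. The Phase

In this section $\varepsilon,t_*,\zeta,\kappa_0$ are as in Proposition 4.3, and constants may depend on them. Put
$$L_k=\rho_k^2\sum_{l\ne k}\frac{\rho_l}{(k-l)^2},\qquad\mathfrak c(z)=16\nu\sum_kL_kh_k(z)^3.$$
Thus $L_k\lesssim\langle k\rangle^{6\beta}$ and $C_N=16\sum_{k\ne0}L_k/k^2$.

### 5.1. Reduction to Proposition 5.1

**Proposition 5.1.** *For $z\ge\kappa_0$,*
$$\mathbb E\Big[1_{\Omega_0}\sup_{|t|\le t_*}\Big|\int_0^t\big(\mathcal J(z;\mathbf q(t'))-\mathfrak c(z)\big)dt'\Big|\Big]\lesssim\frac{\epsilon(z)}z,$$
*where $\epsilon(z)=z^{10\eta}\big(z_N^{4\beta}z^{-5/7}+z_N^{6\beta}z^{-15/14}+z^{-1/14}\big)$.*

We first deduce the convergence and divergence statements. Take $\xi\ge\kappa_0$. Along $\mathbf q_\kappa$ we have $H_\kappa\Sigma=\partial_t\Sigma+H_{\kappa_0}\Sigma$. Integrate the second identity in (3.2) for $H_\kappa$ over time and over $z\in[\xi,Z]$. Let $\kappa\to\infty$ and then $Z\to\infty$. By (3.4), along $\mathbf q$,
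$$\int_0^t\vartheta_\infty(\xi)=it\big(\Upsilon(\xi)-2\nu\mathcal M\big)-\int_\xi^\infty\Big(2i\int_0^t\mathcal J+\Delta\Sigma+\int_0^tH_{\kappa_0}\Sigma\Big)dz.$$
Lemma 3.2, (4.5) and Cauchy's estimate in $z$ give $|\Sigma|\lesssim z^{-3/2}$ and $|H_{\kappa_0}\Sigma|\lesssim z^{-2}$. Also $\int_\xi^\infty\mathfrak c=4\nu\sum L_kh_k(\xi)^2$. Therefore
$$\phi_N(t)=\nu C_Nt+A_N(t)+E_N(t),\qquad\mathbb E\big[1_{\Omega_0}\sup_t|E_N|\big]\lesssim\xi^{-1/2}+\int_\xi^\infty\epsilon(z)\frac{dz}z,\tag{5.1}$$
where
$$A_N(t)=2t\operatorname{Re}\Upsilon(\xi)-2\operatorname{Im}\int_0^t\vartheta_{H_{\kappa_0}}(\xi)-\nu t\Big(C_N+16\sum_kL_k\operatorname{Re}h_k(\xi)^2\Big).$$
For fixed $\xi$, $A_N$ is bounded and Cauchy on $\Omega_0$. For its first two terms, use rotation invariance and the proof of Theorem 2(i). For the last, use $h_k(\xi)^2+k^{-2}=O_\xi(|k|^{-3})$ and dominated convergence.

*Proof of Theorem 2(ii) and of convergence in Theorem 1(i).* If $\beta<\frac5{28}$, then $\epsilon(z)\lesssim z^{-c}$ for some $c>0$, uniformly in $N$. Thus $E_N$ can be made arbitrarily small by taking $\xi$ large. By (4.6) and (5.1), $e^{-i\nu C_Nt}e^{4i\nu\mathcal Mt}\Phi_tq^N$ is Cauchy in probability.

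Returning to $u=\sqrt2\bar q$ gives Theorem 2(ii). Its last assertion follows from the Riemann–Lebesgue lemma. If $\beta<\frac16$, then $C_N$ converges, and so does $u_N$. The same comparison applies to two different values of $p$, by Lemma 3.7.

*Proof of Theorem 1(ii).* For $\frac16\le\beta<\frac14$, we have $C_N\to\infty$ and $\int_\xi^\infty\epsilon(z)\,dz/z=o(C_N)$. Fix any small $t_1>0$. By (5.1), on $\Omega_0$ and outside an event of probability tending to zero, $|\phi_N(t_1)|\ge\pi$. Hence $e^{i\phi_N(t)}=-1$ at some $t\in(0,t_1]$.

By Proposition 4.3(b) and Lemma 3.4, the zeroth Fourier coefficient of $\Phi_t^{H_{\kappa_0}}\tilde{\mathbf q}(t)$ tends to $\bar g_0/\sqrt2$ as $t\to0$, uniformly in $N$ on $\Omega_0\cap\{|g_0|\le R\}$. By (4.6), the zeroth coefficient of $u_N$ therefore passes from $g_0$ to nearly $-g_0$ within time $t_1$. Since $t_1$ is arbitrary, no subsequence of these coefficients is tight in $C([-t_*,t_*];\mathbb C)$. ∎

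We prove Proposition 5.1 in the next three subsections.

### 5.2. Averaging along a Commuting Flow

Fix $z\ge\kappa_0$, and put $w=2z$ and $\ell=z^{10/7}$. Write $Y_c=Y_{c,w}$. Let $\operatorname{av}$ denote the average over $|\operatorname{Re}c|,|\operatorname{Im}c|\le\ell$. Call an error *negligible* if its expected size is $O(\epsilon(z)/z)$.

On $\mathcal K$, Lemma 3.3 gives
$$\mathcal J=2a_4+4a_6-2aa'+O(z\|q\|_z^8),\qquad aa'=a_2a_2'+(a_2a_4)'+O(z\|q\|_z^8).\tag{5.2}$$
For small $\|q\|_z$ this is the power series. Otherwise use the bound on $\mathcal Ea$. In particular $\|1_{\mathcal K}\mathcal J\|_{L^2(\mu)}\lesssim z$. By Proposition 4.3(c),(d) and Cauchy–Schwarz, the contribution of $\Omega_0\setminus\Omega_w$ is negligible.

On $\Omega_w$, consider the surface $\Phi_\tau^{Y_c}\mathbf q_\kappa(t)$, $0\le\tau\le1$. By (3.2),
$$\partial_\tau\omega_{H_\kappa}=\partial_t\omega_{Y_c}+H_{\kappa_0}\omega_{Y_c}.$$
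Integrate in $\tau$ and $t$, and let $\kappa\to\infty$. By (4.5) and Lemma 3.2, $\omega_{Y_c}$ equals a constant plus $O(\ell z^{-2}z^{2\beta-1+4\eta})$. Also $H_{\kappa_0}\omega_{Y_c}=O(\ell z^{-3})$. Since $\Upsilon'$ is conserved, (3.4) gives
$$\int_0^t\mathcal J(\mathbf q(t'))\,dt'=\int_0^t\operatorname{av}\mathcal J(\Phi_1^{Y_c}\mathbf q(t'))\,dt'+O(z^{-1-1/14+4\eta}),\tag{5.3}$$
uniformly in $t$.

It remains to show, for each fixed $t'$ and $q=\mathbf q(t')$, that $\operatorname{av}\mathcal J(\Phi_1^{Y_c}q)-\mathfrak c(z)$ is negligible on $\Omega_w$. The laws of all the points $\Phi_\tau^{Y_c}q$ are dominated by a constant multiple of $\mu$ on this event. Each term below can therefore be estimated in $L^1(\mu)$.

### 5.3. Estimate on the Fluctuations

The term $aa'$ is conserved, so we evaluate it at $q$. The remainders in (5.2) are negligible by Lemma 3.7. By (3.6) and Lemma 3.3, $a_6$ and $(a_2a_4)'$ differ from their means by $O(z^{5\eta}z_N^\beta e_z^5)$ in $L^1(\mu)$. This is also negligible.

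For $a_4$, split $Y_c=Y^{(1)}+Y^{(3)}+Y^{(\ge5)}$ by degree. The linear flow $S_c$ of $Y^{(1)}$ is the multiplier $e^{8i\operatorname{Im}(ch_k(w))}$. It preserves $\mu$, $Q$ and the $L^2$ norm. Duhamel's formula gives
$$a_4(\Phi_1^{Y_c}q)=a_4(S_cq)+\int_0^1\big[(Y^{(3)}+Y^{(\ge5)})(a_4\circ S_{(1-\tau)c})\big](\Phi_\tau^{Y_c}q)\,d\tau.\tag{5.4}$$

**The terms of degree at least eight.** On $\mathcal K$ we have $\|Y^{(\ge5)}\|_{L^\infty}\lesssim\ell\|q\|_z^5$. The gradient of $a_4$ is given by $G_3$. These terms thus have expected size $O(\ell z^{8\eta}e_z^8)$, which is negligible.

**The sextic term.** With $S=S_{(1-\tau)c}$, it is
$$F_{c,\tau}(q)=\tfrac12\int_{\mathbb T}\operatorname{tr}\big(G_3(z;Sq)\,U(SY^{(3)}(q))\big).$$
Differentiate either factor, and use Cauchy–Schwarz and Lemma 3.3. By (3.6),
$$\|F_{c,\tau}-\mathbb EF_{c,\tau}\|_{L^2(\mu)}\lesssim\ell z^{-1+5\eta}z_N^\beta e_z^5\le z^{-1+5\eta}z_N^{6\beta}z^{-15/14}.$$
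This is negligible.

**The quartic term.** Use subscripts $1,\dots,4$ for frequencies with $k_1+k_3=k_2+k_4$. From $a_4=\int_{\mathbb T}n_1qm_1^2$ we obtain
$$a_4=\sum b_z\,\hat q_1\overline{\hat q_2}\hat q_3\overline{\hat q_4},\qquad b_z=-\tfrac12(h_1+h_3)h_2h_4=-\tfrac12h_1h_2h_3h_4\,(4z-i(k_1+k_3)).$$
With $\Pi=(k_1-k_2)(k_1-k_4)$, direct calculation gives
$$h_1-h_2+h_3-h_4=2b_z\Pi.\tag{5.5}$$

The terms with $\Pi=0$ are invariant under $S_c$. They sum to $a_2a_2'+\sum h_k^3|\hat q(k)|^4$. The first expression cancels the corresponding term of $aa'$, and the second is negligible.

Write $\sum^*$ for summation over $\Pi\ne0$. Averaging multiplies these terms by
$$\mathfrak a=\operatorname{av}e^{16i\operatorname{Im}(cb_w)\Pi},\qquad|\mathfrak a|\lesssim\min\big(1,(\ell|b_z\Pi|)^{-1}\big),$$
where we used $|b_w|\sim|b_z|$. The resulting sum has mean zero and variance comparable to
$$\mathcal V=\sum\nolimits^*|b_z\mathfrak a|^2\rho_1\rho_2\rho_3\rho_4\lesssim\ell^{\eta-1}\sum\nolimits^*|b_z|^{1+\eta}|\Pi|^{\eta-1}\rho_1\rho_2\rho_3\rho_4.$$

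Let $K_1\sim K_2\ge K_3\ge K_4\gtrsim z$ be the dyadic sizes of the numbers $z+|k_j|$, in decreasing order. Then $|b_z|\lesssim(K_1K_3K_4)^{-1}$. The sum of $|\Pi|^{\eta-1}$ over such a block is $O((K_1K_3)^\eta K_4)$.

To see this, fix the smallest frequency $k$. Then $|\Pi|=|k-k'||k-k''|$, where $k',k''$ are the two frequencies of opposite conjugation. Summing over them separately gives the claim, unless they are the two largest and $K_1\gg K_3$. In that case $|\Pi|\sim K_1^2$ and there are $O(K_1K_3)$ choices, which again suffices.

Using $\rho_k\lesssim(z_N/z)^{2\beta}(z+|k|)^{2\beta}$ and $4\beta<1$, we conclude that
$$\mathcal V\lesssim\ell^{\eta-1}(z_N/z)^{8\beta}\sum_{K_1\ge K_3\ge K_4\gtrsim z}K_1^{4\beta-1}K_3^{2\beta-1}K_4^{2\beta-\eta}\lesssim z_N^{8\beta}z^{-24/7+\eta}.\tag{5.6}$$
Thus $\mathcal V^{1/2}$ is negligible.

We have shown that $\operatorname{av}\mathcal J(\Phi_1^{Y_c}q)$ differs negligibly from the constant
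$$\mathbb E\big[4a_6-2(a_2a_4)'\big]+2\operatorname{av}\int_0^1\mathbb EF_{c,\tau}\,d\tau.\tag{5.7}$$

### 5.4. Computation of the Mean

Put $\tilde f=f_1-f_2+f_3-f_4$. The Hamiltonian form of $Y_c$ gives
$$Y^{(3)}Q=-8i\nu\sum\nolimits^*\operatorname{Im}(cb_w)\,\tilde f\,\hat q_1\overline{\hat q_2}\hat q_3\overline{\hat q_4}.$$
By (3.5) and (5.5), $\tilde f/\Pi$ is the symbol of $-4\int\operatorname{Re}a_4(z)\,\varpi(z)\,dz$. The variance of this polynomial is bounded uniformly in $N$, by the estimates leading to (4.1). Hence
$$\sum\nolimits^*|\tilde f/\Pi|^2\rho_1\rho_2\rho_3\rho_4\lesssim1.\tag{5.8}$$

The field $Y^{(3)}$ is Hamiltonian. Gaussian integration by parts, justified by frequency truncation, gives $\mathbb E[Y^{(3)}B]=\mathbb E[B\,Y^{(3)}Q]$ for $B=a_4\circ S_{(1-\tau)c}$. There are four Wick pairings, and so
$$\mathbb EF_{c,\tau}=32i\nu\sum\nolimits^*b_z\operatorname{Im}(cb_w)\,e^{16i(1-\tau)\operatorname{Im}(cb_w)\Pi}\,\tilde f\,\rho_1\rho_2\rho_3\rho_4.$$
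The second term of (5.7) is therefore
$$4\nu\sum\nolimits^*b_z(\mathfrak a-1)\frac{\tilde f}\Pi\rho_1\rho_2\rho_3\rho_4.$$
The part containing $\mathfrak a$ is negligible, by (5.6), (5.8) and Cauchy–Schwarz.

In the remaining part, the four terms of $\tilde f$ contribute equally by symmetry. Rename $(k_2,k_3,k_4)=(j,k,l)$, and put $y=j-k+l$. This part equals
$$8\nu\sum_{k\ne j,l}\frac{(h_j+h_l)h_kh_y}{(k-j)(k-l)}\rho_j\rho_k\rho_l=8\nu\sum_{k\ne j,l}(h_j+h_l)h_jh_l\Big(\frac1{(k-j)(k-l)}-h_kh_y\Big)\rho_j\rho_k\rho_l.\tag{5.9}$$
Here we used $x_jx_l=x_kx_y-(k-j)(k-l)$, where $x_k=1/h_k$. All these sums converge absolutely for fixed $N$.

Consider the first term on the right of (5.9). Its kernel is
$$-(h_jh_kh_l)^2\,\frac{x_k^2(x_j+x_l)}{(x_k-x_j)(x_k-x_l)}.$$
For distinct $j,k,l$, the cyclic sum of the fraction is the second divided difference of $x^2(e-x)$, where $e=x_j+x_k+x_l$. This equals $e-e=0$. Only the terms $j=l$ survive, and they give exactly $\mathfrak c(z)$.

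In the second term we may restore $k=j$ and $k=l$, at a cost $O(z_N^{6\beta}z^{-3})$. It then becomes $-16\nu I$, where
$$I=\sum_{j,k,l}h_j^2h_kh_lh_{j-k+l}\,\rho_j\rho_k\rho_l.$$

Finally we compute the first term of (5.7). By (2.3), $a_6=2\int_{\mathbb T}n_1qm_1m_3$. Thus
$$a_6=2\nu\sum_{k_1+k_2-k_3=k_4-k_5+k_6}h_1h_3h_4h_6\,h_{k_4-k_5+k_6}\,\hat q_1\hat q_2\overline{\hat q_3}\,\overline{\hat q_4}\hat q_5\overline{\hat q_6}.$$
Put $B_i=\sum_k\rho_kh_k^i$. Wick's theorem gives
$$\mathbb Ea_2=\nu B_1,\qquad\mathbb Ea_4=-2B_1B_2,\qquad\mathbb Ea_6=4\nu(B_1B_2^2+B_1^2B_3+I).$$
By (3.6) and Lemma 3.3, the covariances in $\mathbb E(a_2a_4)'$ are $O(z_N^{6\beta}z^{-3+4\eta})$. Since $B_i'=-2iB_{i+1}$, where $i$ is the index, we obtain
$$\mathbb E(a_2a_4)'=8\nu(B_1B_2^2+B_1^2B_3)$$
up to a negligible error. The first term of (5.7) is thus $16\nu I$ up to a negligible error, and it cancels $-16\nu I$. Hence (5.7) equals $\mathfrak c(z)$ up to a negligible error. Together with (5.3), this proves Proposition 5.1. ∎

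### 5.5. The Law of the Solution

It remains to prove the assertions about laws in Theorem 1(i). The rotation $q\mapsto e^{4i\nu\mathcal Mt}q$ preserves $\mu$. It therefore suffices to consider $\Phi_tq^N=\Phi_t^{H_{\kappa_0}}\mathbf q(t)$.

On $\mathcal K$, Lemma 3.4 shows that $\Phi_t^{H_{\kappa_0}}$ is, up to rotation, a perturbation bounded in $L^\infty$. Choose $\kappa$ large in terms of this bound and $\varepsilon$. On $\mathcal K\cap\mathcal G_\kappa$, Lemma 3.1 and (4.2) give $|\Delta R_z|\lesssim z^{-3\delta_0}$ for $z\ge\kappa^\theta$. The lower scales contribute a bounded amount to $\Delta Q$, by (G1). Thus $|\Delta Q|\le M_N$ with $\sup_NM_N<\infty$. If $\beta=0$, then $\varpi$ vanishes below $N/2$, so we may take $M_N\to0$.

Proposition 4.3(c) and Lemmata 3.6 and 4.1 now give
$$\mathbb P(\Phi_tq^N\in E)\le2\varepsilon+(1+\varepsilon)e^{M_N}\mu(E).$$
Integrate this against continuous functions on $H^s$ with values in $[0,1]$, and let $N\to\infty$. The resulting inequality extends to Borel sets. Since $\varepsilon$ is arbitrary, it proves absolute continuity. If $\beta=0$, it shows that the law of $u(t)$ is bounded above by white noise, and hence equal to it. This completes the proof of Theorem 1. ∎
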